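\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{definition}
\newtheorem{sthm}[subsection]{Theorem}
\newtheorem{sprop}[subsection]{Proposition}
\newtheorem{slm}[subsection]{Lemma}
\newtheorem{scor}[subsection]{Corollary}
\newcommand{\segment}[2]{\subsection{#2}\label{#1}}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Fp}{{\mathbb{F}_p}}
\newcommand{\Zp}{{\ZZ_p}}
\newcommand{\Qp}{{\QQ_p}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\lie}{\mathfrak{l}}
\newcommand{\Xb}{{\overline X}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\et}{\textrm{\'et}}
\newcommand{\ev}{\operatorname{ev}}
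\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Lie}{\operatorname{Lie}}

\title[A power saving for Chabauty--Kim loci]{Frobenius paths modulo $p$ and a power saving for Chabauty--Kim loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kim's conjecture predicts that the Chabauty--Kim locus of a hyperbolic curve has the same size for every auxiliary prime $p$. The known general bounds grow linearly in $p$. We show that a Selmer variety of codimension at least two saves a power of $p$. For the thrice punctured line over any ring $\ZZ[1/S]$, the locus has $O(p^{3/5+\epsilon})$ points. For every hyperbolic curve over $\QQ$ with a rational base point it has $O(p^{2/3+\epsilon})$ points, unconditionally in genus zero and under the Bloch--Kato conjectures in higher genus.
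\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\segment{i1}{}
Let $S$ be a finite set of primes. Let $X$ be a smooth hyperbolic curve over $\ZZ[1/S]$ with \'etale boundary and a base point, and let $p\notin S$. Kim \cite{kimi,kimii} uses the unipotent fundamental group to define sets
\[
X(\ZZ[1/S])\subset \cdots\subset X(\Zp)_2\subset X(\Zp)_1\subset X(\Zp),
\]
and his conjecture \cite{nabsd} says that $X(\Zp)_{\rm Kim}:=\bigcap_n X(\Zp)_n$ contains only the global points. Dan-Cohen and Schlank \cite{DCS} break this conjecture into four steps by inserting three intermediate loci of motivic origin. An upper bound for the Kim locus therefore bounds the failure of all four steps.

For the thrice punctured line, a refined form of the conjecture is known for $S=\{2\}$ and all odd $p$ \cite{BKL}, and the conjecture has been checked for $S=\{2\},\{3\},\{2,3\}$ and $p<1000$ \cite{CDCL}. For general $X$ and $S$ one has bounds modeled on Coleman's \cite{Coleman}, due to Balakrishnan--Dogra \cite{BDeff}, Betts \cite{Betts} and Betts--Corwin--Leonhardt \cite{BCL}. Each of them counts the zeros of a single Coleman function, one residue disk at a time, and so has order of magnitude $p$. They leave open the possibility that every residue disk contains a counterexample.

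\segment{i2}{}
We obtain a bound of smaller order by using many equations at once. It shows that the proportion of residue disks which could contain a counterexample decays like a power of $p$.

\begin{sthm}[Sparsity of the Kim locus]\label{main}
For every $\epsilon>0$ there are $n$ and $C$, depending on $X$, $S$ and $\epsilon$, such that the following hold for all sufficiently large $p$.
\begin{enumerate}
\item If $X=\PP^1\setminus\{0,1,\infty\}$, then $\#X(\Zp)_n\le Cp^{3/5+\epsilon}$. More generally, if $X$ has genus zero and $r$ geometric cusps, all of them real, then $\#X(\Zp)_n\le Cp^{\frac{r}{2r-1}+\epsilon}$.
\item If $X$ has genus zero, then $\#X(\Zp)_n\le Cp^{2/3+\epsilon}$.
\item In any genus, $\#X(\Zp)_n\le Cp^{2/3+\epsilon}$ provided that the Bloch--Kato hypothesis (BK) of segment \ref{bk} holds at $p$.
\end{enumerate}
\end{sthm}

The source of these estimates is the following unconditional theorem.

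\begin{sthm}[Power saving, preliminary version]\label{prelim}
Fix $n$, and let $m$ be the dimension of the depth $n$ quotient of the unipotent fundamental group. Suppose that the local Selmer dimension exceeds the standard upper bound for the global one by $c\ge2$. Then
\[
\#X(\Zp)_n=O\big(p^{\frac{m+1}{m+c}}\big).
\]
\end{sthm}

\noindent
Theorem \ref{saving} is the precise version. Setting $c=1$ in the exponent gives the order of magnitude of Coleman's bound. The theorem also applies to quadratic Chabauty (corollary \ref{quad}).

\segment{i3}{The case of one logarithm}
On Teichm\"uller points $z$, the function $\frac1p\log(1-z)$ reduces modulo $p$, up to sign, to the rational function
\[
\frac1{(1-x)^p}\sum_{0<j<p}\frac{x^j}j .
\]
Its degree is about $p$, so counting zeros by degree says nothing about its zeros in $\Fp$. It does, however, satisfy a simple differential equation. Mit'kin \cite{Mitkin} and Heath-Brown \cite{HB} applied the method of Stepanov \cite{Stepanov,Bombieri} to this equation, and showed that the truncated logarithm takes each value $O(p^{2/3})$ times on $\Fp$. Ghosh--Ward \cite{GW} study other truncated series in the same spirit, and Besser \cite{BesserFin} relates truncated polylogarithms to $p$-adic ones.

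\segment{i4}{The general case}
We follow that plan for the whole path torsor of an arbitrary curve. In section \ref{frobsec} we show that the Frobenius invariant paths are governed, modulo $p$, by a rational map $\Phi$ of degree $O(p)$ from the curve to its de Rham fundamental group, and that $\Phi$ satisfies a two-sided differential equation. The construction is a divided Frobenius in the style of Deligne--Illusie \cite{DI} and Faltings \cite{Faltings}.

Stepanov's method requires a proof that the auxiliary function is nonzero. The coordinates of $\Phi$ are functions on a curve, so they satisfy many algebraic relations. The main point, proved in section \ref{zerosec}, is that they satisfy none until the number of monomials is comparable to $p$, even if $p$th powers are allowed as coefficients. The proof adapts ideas from the zero estimates of Philippon \cite{Philippon} and Nesterenko \cite{Nesterenko} to characteristic $p$. In section \ref{countsec} we combine this with Betts's control of the Hilbert function of the Selmer variety \cite{Betts}. Section \ref{dimsec} contains the dimension counts.

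\segment{i5}{}
These results fall short of Kim's conjecture, which would give a bound independent of $p$. Our exponent is always larger than $1/2$. In positive genus, (BK) serves only to provide a depth $n$ which works for all $p$. Zehavi \cite{Zehavi} has recently approached the dimension inequality through noncommutative Iwasawa theory, but we do not know how to obtain a uniform depth that way.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Path torsors and Selmer schemes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\segment{setup}{}
Let $\Xb$ be a smooth projective geometrically connected curve of genus $g$ over $\QQ$, and let $E$ be a reduced divisor such that $X=\Xb\setminus E$ is hyperbolic. Fix $b\in X(\QQ)$ and $n\ge1$. Kim's loci grow with $S$ and do not depend on the base point, so for upper bounds we lose nothing by ignoring tangential base points in genus zero.

Unless stated otherwise, \emph{constants} depend only on $(X,b,n)$ and on the choices made over $\QQ$ in segments \ref{torsor}--\ref{spread}. The letter $C$ denotes a constant which may change from line to line. The prime $p$ is assumed to be larger than a suitable constant.

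\segment{torsor}{}
Let $U$ be the largest quotient of nilpotency class $n$ of the unipotent de Rham fundamental group of $(X,b)$. Let $\uu$ be its Lie algebra, $\uu=\uu^1\supset\uu^2\supset\cdots$ the descending central series, and $m=\dim\uu$. Paths from $b$ form a right $U$-torsor $\Pp$ on $\Xb$. It has a connection with logarithmic poles along $E$ and is pointed (that is, trivialized) at $b$. We use the following standard facts \cite{Deligne89,Hadian,kimii}.
\begin{enumerate}
\item[(P1)] Let $G$ be a unipotent group of class $\le n$ over a field of characteristic zero, and let $\Qq$ be a pointed $G$-torsor on $\Xb$ with logarithmic connection. There is a unique homomorphism $\alpha:U\to G$ admitting a pointed horizontal isomorphism $\alpha_*\Pp\cong\Qq$, and this isomorphism is unique.
\item[(P2)] The Hodge filtration satisfies $F^1\uu=0$, $F^{-n}\uu=\uu$ and $[F^i,F^j]\subset F^{i+j}$. The torsor $\Pp$ has a reduction $F^0\Pp$ to $F^0U$. The connection form of a local section of $F^0\Pp$ takes values in $F^{-1}\uu$.
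\item[(P3)] The formal horizontal section through any geometric point of $\Pp|_X$ is Zariski dense.
\end{enumerate}

\segment{coords}{Coordinates}
Choose a basis $e_1,\dots,e_m$ of $\uu$ adapted to the descending central series, and let $y_1,\dots,y_m$ be the corresponding exponential coordinates on $U$. We give $y_j$ \emph{weight} $l$ if $e_j\in\uu^l\setminus\uu^{l+1}$, and we order the basis by increasing weight. Let $h$ be the number of coordinates of weight one. The group law does not increase weights, and its top weight part is the group law attached to $\gr\uu$.

For $v\in\uu$ let $L_v$ and $R_v$ be the derivations of $\Oo(U)$ given by infinitesimal left and right multiplication by $v$. If $v\in\uu^l$ they lower weights by at least $l$.

\segment{charts}{Charts}
Cover $\Xb$ by finitely many affine opens $V_i$ with \'etale maps $t_i:V_i\to\Af^1$. We arrange that $E\cap V_i$ is either empty or the zero scheme of $t_i$, and that each point of $E$ lies in only one chart. We single out a chart $(V,t)=(V_0,t_0)$ such that $V\subset X$, the function $t$ is invertible on $V$, and $t$ has a simple zero at $b$.

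Choose sections $s_i$ of $F^0\Pp$ over $V_i$, with $s_j=s_i\gamma_{ij}$. A section $s_i\gamma$ is horizontal when $d\gamma=\omega_i\gamma$, where $\omega_i\in F^{-1}\uu\otimes\Omega^1_{V_i}(\log E)$. Write
\[
\omega_0=\nu\,dt,\qquad \nu=\textstyle\sum_j\nu_je_j .
\]
The forms $\nu_1dt,\dots,\nu_hdt$ represent a basis of $H^1_\dR(X)\subset H^1_\dR(V)$, so they have no residue at $b$. Hence
\[
\tag{*}
\nu_1dt,\ \dots,\ \nu_hdt,\ dt/t \quad\text{are linearly independent in } H^1_\dR(V).
\]

\segment{spread}{Integral models}
Choose an effective divisor $E_0$ of degree $\ge2g+1$ with support $\Xb\setminus V$, and put $\Ll_A=H^0(\Xb,\Oo(AE_0))$. We take $E_0$ so large that
\[
t^{\pm1},\ \nu_j,\ t\nu_j\in\Ll_1,\qquad \tfrac d{dt}\Ll_A\subset\Ll_{A+1}.
\]
For $A\ge1$, the space $\Ll_A$ is spanned by products of $A$ elements of $\Ll_1$, and $A<\dim\Ll_A\le CA$.

We spread everything out over a ring $R=\ZZ[1/N]$ with $n!\mid N$. We may assume that the $F^i\uu$ and $\uu^l$ are direct summands of $\uu_R$, that $\gr\uu_R$ is generated in degree one, and that the abelianization $\Pp^{\rm ab}$ identifies $\Hom(\uu_R^{\rm ab},R)$ with $H^1(\Xb_R,\Omega^\bullet(\log E))$.

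For $z\in(X\cap V_i)(\Zp)$, write the unique Frobenius invariant path from $b$ to $z$ \cite{Besser} as $s_i(z)\gamma_z$, with $\gamma_z\in U(\Qp)$. This path varies horizontally on each residue disk. The coset $F^0U\cdot\gamma_z$ does not depend on $i$, and is the unipotent Albanese image of $z$.

\segment{selmer}{Selmer schemes}
Let $\Pi$ be a Galois equivariant quotient of the depth $n$ quotient $U^\et$ of the $\Qp$-unipotent \'etale fundamental group. Let $\Pi_k$ be the graded piece of $\Lie\Pi$ of motivic weight $-k$. Let $S$ be a finite set of primes not containing $p$. For each prime $\ell\notin S\cup\{p\}$ fix a class $\xi_\ell\in H^1(\QQ_\ell,\Pi)$, trivial for almost all $\ell$.

Let $\Sel$ be the scheme of global classes which are crystalline at $p$ and restrict to the $\xi_\ell$. Let $X(\Zp)_\Pi$ be the set of points whose class in $H^1_f(\Qp,\Pi)$ lies in the Zariski closure of the image of $\Sel$. When $(X,b)$ has good reduction outside $S$, $\Pi=U^\et$, and all $\xi_\ell$ are trivial, this is $X(\Zp)_n$. We define the \emph{Selmer codimension} by
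\[
c(\Pi)=\sum_k\Big(\dim H^1_f(\Qp,\Pi_k)-\dim H^1_f(\QQ,\Pi_k)-\sum_{\ell\in S}\dim H^1(\QQ_\ell,\Pi_k)\Big).
\]

\segment{betts}{}
Let $\Pi^\dR$ be the quotient of $U_\Qp$ which corresponds to $\Pi$ under $p$-adic Hodge theory. There is an isomorphism $H^1_f(\Qp,\Pi)\cong F^0\backslash\Pi^\dR$ which sends the class of $z$ to the image of $\gamma_z$ \cite{kimii,Olsson}. Both sides have dimension $d=\sum_k\dim H^1_f(\Qp,\Pi_k)$.

Betts \cite{Betts} equips the coordinate rings of these schemes and of $\Sel$ with motivic weight filtrations, the one on $\Oo(F^0\backslash\Pi^\dR)$ being induced from $\Oo(\Pi^\dR)$. He proves that this isomorphism and the localization map are filtered. He also proves that the dimension of the part of $\Oo(\Sel)$ of motivic weight $\le w$ is at most the sum of the coefficients in degrees $\le w$ of
\[
\prod_k(1-x^k)^{-\dim H^1_f(\QQ,\Pi_k)-\sum_{\ell\in S}\dim H^1(\QQ_\ell,\Pi_k)} .
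\]
In particular that dimension is at most $(w+1)^{d-c(\Pi)}$.

\begin{sprop}\label{hilb}
There is a closed subvariety $W\subset U_\Qp$, stable under left multiplication by $F^0U$, with the following properties. We have $\gamma_z\in W$ for all $z\in X(\Zp)_\Pi$. For every $D\ge1$, the polynomials of degree $\le D$ in the $y_j$ span a space of functions on $W$ of dimension at most $CD^{m-c(\Pi)}$.
\end{sprop}

\begin{proof}
Let $W$ be the preimage of the closure of the image of $\Sel$, and let $H\subset U_\Qp$ be the preimage of $F^0\Pi^\dR$. A Malcev basis of $\uu_\Qp$ passing through $\Lie H$ gives an isomorphism of varieties $U_\Qp\cong\Af^{m-d}\times\Af^d$ whose second projection is $U\to H\backslash U=F^0\backslash\Pi^\dR$. This isomorphism and its inverse have degree bounded in terms of $m$. Each $y_j$ has motivic weight at most $2n$, so the coordinates of $\Af^d$ have motivic weight at most $C$.

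A polynomial of degree $\le D$ on $U$ is therefore a sum of products of a polynomial of degree $\le CD$ on $\Af^{m-d}$ and a function of motivic weight $\le CD$ on $\Af^d$. Now apply segment \ref{betts}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Frobenius paths modulo $p$}\label{frobsec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

If $\theta$ is a function with values in $\uu_\Fp$, we write $\theta^{(p)}$ for the result of raising its coordinates to the $p$th power. Our goal in this section is the following theorem.

\begin{sthm}[Frobenius modulo $p$]\label{frob}
There are an automorphism $\alpha$ of $U_\Qp$, a morphism $\Phi:V_\Fp\to U_\Fp$, and an element $\theta\in\uu_\Fp\otimes\Oo(V_\Fp)$ with the following properties.
\begin{enumerate}
\item The coordinates of $\theta$ are $\Fp$-linear combinations of the $\nu_j$, and
\[
\frac{d\Phi}{dt}=\nu\,\Phi-\Phi\,t^{p-1}\theta^{(p)}.
\]
\item Let $z\in V(\Zp)$ have reduction $x$. Then $u_z:=\gamma_z\,\alpha^{-1}(\gamma_z)^{-1}$ lies in $U(\Zp)$, and its reduction $\bar u_z$ satisfies
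\[
\Phi(x)=\bar u_z\exp\big(-w_z\theta(x)\big)\quad\text{for some }w_z\in\Fp .
\]
\item The coordinates of $\Phi$ are rational functions of degree at most $Cp$.
\end{enumerate}
\end{sthm}

\segment{tilde}{}
By (P2), the lattice
\[
\tilde\uu=\sum_{j\ge0}p^jF^{-j}\uu_\Zp\subset\uu_\Qp
\]
is a Lie ring. Let $\tilde U$ be the corresponding group over $\Zp$. Its generic fiber is $U_\Qp$.

\begin{slm}\label{transport}
Let $B$ be a $p$-adically complete flat $\Zp$-algebra. Let $f,f'\in(X\cap V_i)(B)$ be congruent modulo $p$, and write $t_i(f')=t_i(f)+pw$. Then parallel transport from $f$ to $f'$ is given, in the trivialization $s_i$, by an element $T\in\tilde U(B)$ with
\[
\log T\equiv w\cdot p\,\tfrac{\omega_i}{dt_i}(f)\pmod{p\tilde\uu\otimes B}.
\]
\end{slm}

\begin{proof}
Since $t_i$ is \'etale, the Taylor coefficients $a_k$ of $\omega_i/dt_i$ at $f$ lie in $F^{-1}\uu\otimes B$. Thus $pa_k\in\tilde\uu\otimes B$. The transport solves
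\[
\frac{dT}{dw}=\Big(\sum_{k\ge0}(pa_k)\,p^kw^k\Big)T,\qquad T(0)=1 .
\]
By the Magnus expansion \cite{Strichartz}, $\log T$ is a sum of brackets of $pa_{k_1},\dots,pa_{k_l}$ with $l\le n$. Put $K=\sum k_j$. The coefficient of such a bracket is $p^Kw^{K+l}$, multiplied by an element of $\ZZ[1/n!]$, and divided by $l$ positive integers which are at most $K+n$.

The only term with $K=0$ is $w\cdot pa_0$. For $K\ge1$, the coefficient has valuation at least $K$ if $K+n<p$, and at least $K-n\log(K+n)/\log p$ otherwise. Since $p>2n$, this is at least $1$, and it tends to infinity with $K$.
\end{proof}

\segment{pullback}{}
Let $\phi_i$ be the lift of Frobenius to the $p$-adic completion of $V_i$ with $\phi_i^*t_i=t_i^p$. The torsors $\phi_i^*\Pp$ are glued on overlaps by parallel transport. Their transition functions are
\[
h_{ij}=\phi_i^*(\gamma_{ij})\,T_{ij},
\]
where $T_{ij}$ is the transport from $\phi_j$ to $\phi_i$ in the trivialization $s_j$. Overlaps lie in $X$ and $\gamma_{ij}$ takes values in $F^0U$, so $h_{ij}$ takes values in $\tilde U$ by lemma \ref{transport}. The map $\phi_i^*$ is divisible by $p$ on logarithmic one-forms, so the connection forms $\phi_i^*\omega_i$ take values in $pF^{-1}\uu\subset\tilde\uu$.

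We obtain a $\tilde U$-torsor $\Qq$ with logarithmic connection on the formal completion of $\Xb_\Zp$, hence on $\Xb_\Zp$ by the existence theorem. Transport from $b$ to $\phi_i(b)$ makes it pointed. Its generic fiber is the crystalline Frobenius pullback of $\Pp$ \cite[\S11]{Deligne89}, \cite{CLS}. So (P1) gives an isomorphism
\[
\iota:\alpha_*\Pp\xrightarrow{\sim}\Qq\quad\text{over }\Qp ,
\]
where $\alpha$ is the automorphism of $U_\Qp$ induced by the Frobenius pullback functor.

\begin{slm}\label{integral}
The map $\alpha$ is an isomorphism $U_\Zp\to\tilde U$, and $\iota$ is defined over $\Zp$.
\end{slm}

\begin{proof}
The ideals $\tilde\uu^l=\tilde\uu\cap\uu^l_\Qp$ form a central series with torsion-free quotients. Suppose that $\alpha$ and $\iota$ are integral modulo $\tilde\uu^l$, and put $\mathfrak z=\tilde\uu^l/\tilde\uu^{l+1}$. For $j\le h$, choose $\beta(e_j)\in\tilde\uu/\tilde\uu^{l+1}$ lifting $\alpha(e_j)\bmod\tilde\uu^l$. The differences $\beta(e_j)-\alpha(e_j)$ lie in the central subspace $\mathfrak z\otimes\Qp$. Adding to $\alpha$ the resulting map $\uu^{\rm ab}\to\mathfrak z\otimes\Qp$ therefore extends $\beta$ to a homomorphism of Lie algebras. It is integral, because $e_1,\dots,e_h$ generate $\uu_\Zp$.

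Now $\beta_*\Pp$ and $\Qq\bmod\tilde\uu^{l+1}$ are two integral lifts of one pointed torsor with connection. They differ by a class in
\[
H^1\big(\Xb_\Zp,\Omega^\bullet(\log E)\big)\otimes\mathfrak z=\Hom(\uu_\Zp^{\rm ab},\mathfrak z).
\]
After changing $\beta$ by this class, they are isomorphic over $\Zp$. By the uniqueness in (P1), $\alpha$ and $\iota$ are integral modulo $\tilde\uu^{l+1}$. By induction they are integral.

It remains to show that $\alpha(\uu_\Zp)$ is all of $\tilde\uu$. The filtered space $\uu_\Qp$ with Frobenius $\alpha^{-1}$ comes from a crystalline representation \cite{Olsson}, so it is weakly admissible. Hence $v_p(\det\alpha)=\sum_jj\dim\gr_F^{-j}\uu$. This is also the length of $\uu_\Zp/\tilde\uu$.
\end{proof}

\segment{pf1}{Proof of theorem \ref{frob}, parts (1) and (2)}
By lemma \ref{integral}, $\iota^{-1}$ is an isomorphism $\alpha^{-1}_*\Qq\to\Pp$ of $U$-torsors over $\Zp$. On the completion of $V_i$ it is left multiplication by an integral $U$-valued function $\Phi_i$. Horizontality means that
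\[
d\Phi_i=\omega_i\Phi_i-\Phi_i\,\alpha^{-1}(\phi_i^*\omega_i).
\]
Let $\Phi$ and $\theta$ be the reductions modulo $p$ of $\Phi_0$ and $\alpha^{-1}(p\nu)$. Since $\phi_0^*\omega_0=p\,\phi_0^*(\nu)\,t^{p-1}dt$, we obtain (1).

Let $T$ be the transport from $z$ to $\phi_0(z)$. Frobenius acts on paths from $b$ to $z$ by the composite
\[
\Pp_z\to(\alpha_*\Pp)_z\xrightarrow{\iota}\Qq_z=\Pp_{\phi_0(z)}\xrightarrow{T^{-1}}\Pp_z ,
\]
that is, by $\gamma\mapsto T^{-1}\alpha(\Phi_0(z)^{-1}\gamma)$. The invariance of $\gamma_z$ thus reads
\[
u_z=\Phi_0(z)\,\alpha^{-1}(T).
\]
By lemma \ref{transport}, $\alpha^{-1}(T)$ lies in $U(\Zp)$ and reduces to $\exp(w_z\theta(x))$, where $w_z$ is the reduction of $(t(z)^p-t(z))/p$. This gives (2).

\segment{pf2}{Proof of part (3)}
On $V\cap V_i$ we have $\Phi_0=\gamma_{0i}\,\Phi_i\,\alpha^{-1}(h_{i0})$. Write $\phi_i^*t=t^p+pw_i$. By lemma \ref{transport}, reduction modulo $p$ gives
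\[
\Phi=\gamma_{0i}\cdot\Phi_i\cdot\big(\alpha^{-1}\gamma_{i0}\big)^{(p)}\cdot\exp\big(w_i\theta^{(p)}\big).
\]
Here $\alpha^{-1}$ is applied to $F^0U$, where it is integral and linear in exponential coordinates. So the first and third factors, and $\theta^{(p)}$, have coordinates of degree $O(p)$.

To bound $w_i$, fix an irreducible $G\in\ZZ[x,y]$ with $G(t_i,t)=0$. Write $G(x^p,y^p)=G^p+pG_1$, so that $\deg G_1\le p\deg G$. Expanding $G(t_i^p,t^p+pw_i)=0$ gives
\[
w_i\equiv-G_1(t_i,t)\big/\tfrac{\partial G}{\partial y}(t_i,t)^p\pmod p ,
\]
which has degree $O(p)$. Since $\Phi_i$ is regular on $V_i$, the coordinates of $\Phi$ have $O(p)$ poles on $V_i$, counted with multiplicity. Summing over $i$ completes the proof of theorem \ref{frob}. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A zero estimate in characteristic $p$}\label{zerosec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\segment{der}{}
In this section $V$, $U$ and $\Ll_A$ are taken over $\Fp$, as are all tensor products. Let $K$ be the function field of $\Xb_\Fp$, and let $k=K^p$, so that $[K:k]=p$. We treat $k$ as a new field of constants, and set
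\[
Y=(V\times U)_k,\qquad \Oo(Y)=k\otimes\Oo(V)\otimes\Oo(U).
\]
There is a $k$-algebra homomorphism
\[
\ev:\Oo(Y)\to K,\qquad a\otimes f\otimes P\mapsto a\,f\,P(\Phi).
\]
Its restriction to $\Oo(V_k)$ is already surjective, since $K=k[t]$. Let $J$ be its kernel, a maximal ideal. Put $\eta=(t\theta)^{(p)}\in\uu\otimes k$, and consider the $k$-linear derivation
\[
\partial=\frac d{dt}+L_\nu-\frac1t\,R_\eta
\]
of $\Oo(Y)$. By theorem \ref{frob}(1) we have $\ev\circ\,\partial=\frac d{dt}\circ\ev$. In particular $\partial J\subset J$.

Let $\Vv\subset\Oo(U)$ be the space of polynomials of weight $\le n$, and let $\Vv^D$ be the span of the products of $D$ elements of $\Vv$. It contains all polynomials of degree $\le D$, and is stable under every $L_v$ and $R_v$. Set
\[
H(A,D)=k\otimes\Ll_A\otimes\Vv^D .
\]
Then $\partial H(A,D)\subset H(A+1,D)$.

\begin{sthm}[Zero estimate]\label{zero}
There is a constant $C_0$ with the following property. If $q\ge C_0$ and $D\ge1$ are integers with $C_0\,qD^{m+1}<p$, then $\ev$ is injective on $H(qD,D)$.
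\end{sthm}

The range is optimal up to the constant, because $\dim_kH(qD,D)$ has order $qD^{m+1}$ and $\dim_kK=p$. The proof will show that the derivatives of a relation cut out a subvariety with high multiplicity. That subvariety then has small degree, and so satisfies a smaller relation.

\segment{degrees}{}
Embed $Y$ in affine space by a basis of $H(q,1)$. Polynomials of degree $\le D$ restrict to $H(qD,D)$. The projective closure of $Y$ is a Segre product, so $\deg Y\le Cq$. Let $Z\subset Y$ be an integral closed subscheme of dimension $d$, with ideal $\pp$. We need three facts about degrees, which we justify since $k$ is imperfect.
\begin{enumerate}
\item[(D1)] The image of $H(qD,D)$ in $\Oo(Z)$ has dimension at most $(D+1)^d\deg Z$.
\item[(D2)] Let $z_1,\dots,z_i\in H(q,1)$ be algebraically independent on $Z$. Every algebraic extension of $k(z_1,\dots,z_i)$ inside $k(Z)$ has degree at most $\deg Z$.
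\item[(D3)] Let $I$ be an ideal generated by elements of $H(qD,D)$, and suppose that $Z$ is an irreducible component of its zero set. Then
\[
\operatorname{length}\big(\Oo(Y)_\pp/I\big)\cdot\deg Z\le D^{m+1-d}\deg Y .
\]
\end{enumerate}
For (D1), compare \cite{Chardin}. The closure $\overline Z$ satisfies $h^0(\overline Z,\Oo(D))\le\binom{D+d}d\deg Z$. This follows by induction from the restriction sequence for the generic hyperplane section, which is integral over a purely transcendental extension of $k$, and from $h^0(\overline Z,\Oo(-1))=0$ when $d>0$.

For (D2), complete the $z_j$ by coordinate functions to a transcendence basis. The degree of $k(Z)$ over the field which they generate is the degree of a linear projection, hence at most $\deg Z$.

For (D3), choose $m+1-d$ general linear combinations of the generators. They form a system of parameters in the regular local ring $\Oo(Y)_\pp$. Their colength is their intersection multiplicity along $Z$, and it is at least the colength of $I$. Now apply B\'ezout's inequality \cite[\S12.3]{Fulton}.

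\begin{slm}\label{primitive}
Let $f\in k(V)$ have degree $<p$, and suppose that
\[
df=c_0\,\frac{dt}t+\sum_{j\le h}c_j\nu_j\,dt\qquad(c_j\in k).
\]
Then all the $c_j$ vanish.
\end{slm}

\begin{proof}
Work over $\overline k$. At a pole of $f$, whose order $e$ is less than $p$, the form $df$ has a pole of order $e+1$. So $f\in H^0(\Oo(E_1))$, where $E_1$ is a fixed divisor over $R$ bounding the poles of the forms on the right. By \ref{charts}(*), those forms and the differentials of a basis of $H^0(\Xb_\QQ,\Oo(E_1))/\QQ$ are linearly independent over $\QQ$. They remain so modulo every large prime.
\end{proof}

\begin{sprop}[Invariant subvarieties are large]\label{stable}
If $\pp\neq0$ and $\partial\pp\subset\pp$, then $\deg Z\ge p$.
\end{sprop}

\begin{proof}
Suppose first that $Z$ lies over a closed point of $V_k$. The residue field of that point carries a $k$-derivation with $t\mapsto1$. So it is inseparable over $k$, and (D2) gives $\deg Z\ge p$.

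Now suppose that $Z$ dominates $V_k$ and that $\deg Z<p$. Let $i$ be minimal such that $y_1,\dots,y_i$ are algebraically dependent over $k(V)$ on $Z$. The kernel of $k(V)[y_1,\dots,y_i]\to k(Z)$ is generated by an irreducible polynomial $Q$, of weight $w\ge1$ say. We normalize $Q$ so that some monomial of weight $w$ has coefficient $1$. Let $L\subset k(Z)$ be the field generated by $k(V)$ and $y_1,\dots,y_i$.

If $Q$ involves $y_j$, then $\deg_{y_j}Q\le[L:k(t,(y_l)_{l\ne j})]$. By (D2), all partial degrees of $Q$ are less than $p$. The coefficients of $Q$ generate a line bundle on $\Xb_k$, and its degree bounds their degrees as rational functions. If that degree is positive, it is the degree of the closed point cut out by $Q$ on $\Xb_{k(y_1,\dots,y_i)}$, namely $[L:k(y_1,\dots,y_i)]$. By (D2) again, all coefficients of $Q$ have degree less than $p$.

The operators $L_\nu$ and $R_\eta$ lower weights. So $\partial$ preserves $k(V)[y_1,\dots,y_i]$, and $\partial Q$ is a multiple of $Q$ of weight $\le w$. The normalized monomial has coefficient zero in $\partial Q$. Hence $\partial Q=0$.

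Let $Q_w$ and $Q_{w-1}$ be the two top homogeneous parts of $Q$. The weight $w$ part of $\partial Q=0$ says that the coefficients of $Q_w$ have zero differential. Their degrees are less than $p$, so they lie in $k$. The weight $w-1$ part says that
\[
dQ_{w-1}+\sum_{j\le h}\big(L^{\gr}_{e_j}Q_w\big)\,\nu_j\,dt-\big(R^{\gr}_{\eta_1}Q_w\big)\frac{dt}t=0 .
\]
Here $d$ acts on coefficients, $\eta_1$ is the weight one part of $\eta$, and the superscript refers to the group attached to $\gr\uu$. Apply lemma \ref{primitive} to the coefficient of each monomial. We find that $L^{\gr}_{e_j}Q_w=0$ for all $j\le h$.

These $e_j$ generate $\gr\uu$, so $Q_w$ is killed by $L_v^{\gr}$ for every $v$. These vector fields span the tangent bundle, so all partial derivatives of $Q_w$ vanish. Its partial degrees are less than $p$, so $Q_w$ is constant. This contradicts $w\ge1$.
\end{proof}

\segment{zeroproof}{Proof of theorem \ref{zero}}
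By (D3) there is a constant $C_1$ such that every component $Z$ of dimension $d$ of an ideal generated in $H(q(D+1),D+1)$ satisfies
\[
\tag{*}
\text{length}\cdot\deg Z\le C_1\,qD^{m+1-d}.
\]
Fix an integer $T>2^{m+1}m!\,C_1$, and take $C_0\ge\max\{C_1,\ (m+1)T,\ \deg E_0\}$.

Suppose that the theorem fails for some $q$. Take $D\ge1$ minimal such that $J\cap H(qD,D)$ contains an element $Q\ne0$. For $0\le s\le m+1$ put
\[
I_s=(Q,\partial Q,\dots,\partial^{sT}Q)\subset J .
\]
Since $q\ge(m+1)T$, these ideals are generated in $H(q(D+1),D+1)$. The dimensions of their zero sets at the point $J$ are nonincreasing and lie between $0$ and $m$. So for some $s$, the zero sets of $I_s$ and $I_{s+1}$ have a common irreducible component $Z$ through $J$. Let $d$ be its dimension and $\pp\subset J$ its ideal.

By (*) we have $\deg Z<p$. Proposition \ref{stable} therefore provides $G\in\pp$ with $\partial G\notin\pp$. In the local ring at $\pp$, consider the ideals
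\[
\mathfrak q_l=\{F:\ F,\partial F,\dots,\partial^lF\in\pp\Oo(Y)_\pp\}.
\]
We have $I_s\subset\mathfrak q_T$, since $I_{s+1}\subset\pp$. For $1\le l\le T<p$ we have $G^l\in\mathfrak q_{l-1}\setminus\mathfrak q_l$, since $\partial^l(G^l)\equiv l!\,(\partial G)^l$ modulo $\pp$. So $I_s$ has colength greater than $T$ along $Z$, and
\[
\deg Z\le C_1\,qD^{m+1-d}/T .
\]

Suppose that $D\ge2$. By (D1), the image of $H(q(D-1),D-1)$ in $\Oo(Z)$ has dimension at most $C_1qD^{m+1}/T$. The space itself has dimension at least
\[
q(D-1)\binom{D-1+m}m\ge\frac{qD^{m+1}}{2\,m!},
\]
which is larger. So it meets $\pp\subset J$ nontrivially, contrary to the minimality of $D$.

Suppose that $D=1$. The image of $H(q,1)$ in $\Oo(Z)$ has dimension at most $2^mC_1q/T<q$. So $J$ contains a nonzero $f\in k\otimes\Ll_q$. Then $f$ vanishes at a closed point of $V_k$ with residue field $K$, which has degree $p$. But $f$ has degree at most $q\deg E_0<p$. This contradiction completes the proof. \qed

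%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Counting points}\label{countsec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\begin{sthm}[Unlikely values of the Albanese map]\label{count}
Let $2\le c\le m$ and $\kappa\ge1$. Let $W\subset U_\Qp$ be a closed subvariety which is stable under left multiplication by $F^0U$. Suppose that for every $D\ge1$, the polynomials of degree $\le D$ span a space of dimension at most $\kappa D^{m-c}$ on $W$. Then
\[
\#\{z\in X(\Zp):\gamma_z\in W\}\le C\,p^{\frac{m+1}{m+c}} .
\]
\end{sthm}

In the theorem and its proof, constants (including the lower bound on $p$) may also depend on $\kappa$. Call a point $z$ with $\gamma_z\in W$ a \emph{solution}. We first bound the number of residue disks which contain a solution, and then the number of solutions in one disk.

\segment{rank}{}
Only $O(1)$ residue disks lie outside $V$. Let $\Sigma\subset V(\Fp)$ be the set of reductions of solutions in $V(\Zp)$, and choose one solution $z$ above each $x\in\Sigma$. We claim that for $A\ge D$, the functions
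\[
\tag{*}
x\mapsto f(x)\,P(\Phi(x))\qquad(f\in\Ll_A,\ P\in\Vv^D)
\]
span a subspace of $\Fp^\Sigma$ of dimension at most $CAD^{m-c+1}$.

The map $\gamma\mapsto\gamma\,\alpha^{-1}(\gamma)^{-1}$ has degree at most $n$ in exponential coordinates. So the matrix of values at the points $u_z$ of the monomials of degree $\le nD$ has rank at most $\kappa(n^2D)^{m-c}$ over $\Qp$. Its entries lie in $\Zp$, and reduction modulo $p$ cannot increase the rank.

By theorem \ref{frob}(2), $P(\Phi(x))$ is a polynomial of degree $\le nD$ in the coordinates of $\bar u_z$ and of $w_z\theta(x)$. Hence each function (*) is a sum of products of three factors: an element of $\Ll_{A+nD}$, a power $w_z^j$ with $j\le nD$, and a monomial of degree $\le nD$ in $\bar u_z$. The claim follows.

\segment{aux}{The auxiliary function}
Write $\Ll_B^{(p)}\subset k$ for the $\Fp$-space of $p$th powers of elements of $\Ll_B$. For integers $q,D\ge1$ to be chosen, consider the $\Fp$-subspaces
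\[
\Ff(B,A)=\Ll_B^{(p)}\otimes\Ll_A\otimes\Vv^D\subset H(A,D).
\]
The coordinates of $\eta$ lie in $\Ll_1^{(p)}$, so $\partial\Ff(B,A)\subset\Ff(B+1,A+1)$. We look for a nonzero $F\in\Ff(D,qD)$ such that
\[
\tag{*}
\ev(\partial^jF)(x)=0\qquad\text{for all }x\in\Sigma\text{ and }0\le j<qD .
\]

For these $j$ we have $\partial^jF\in\Ff(2qD,2qD)$. At a point of $V(\Fp)$, the functions $f^p$ and $f$ take the same value. So the restriction of $\ev(\partial^jF)$ to $\Sigma$ lies in the space of segment \ref{rank} with $A=4qD$. Thus (*) amounts to at most
\[
C_2\,q^2D^{m-c+3}
\]
linear conditions, for a constant $C_2\ge1$. On the other hand,
\[
\dim\Ff(D,qD)\ge qD^{m+2}/m!\,.
\]
We take
\[
D=\Big\lfloor\big(p/2C_0\big)^{\frac1{m+c}}\Big\rfloor,\qquad q=\Big\lfloor\frac{D^{c-1}}{2\,m!\,C_2}\Big\rfloor .
\]
Then there are more unknowns than conditions, so $F$ exists. Moreover $C_0qD^{m+1}<p$, and $q\ge C_0$ for large $p$ because $c\ge2$. By theorem \ref{zero}, $\ev(F)\ne0$.

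\segment{disks}{}
By theorem \ref{frob}(3), the rational function $\ev(F)$ has degree at most $CpD$. Its derivatives of order less than $qD$ vanish on $\Sigma$. Since $qD<p$, it vanishes to order at least $qD$ at each point of $\Sigma$. Hence
\[
\#\Sigma\le\frac{CpD}{qD}\le\frac{Cp}{D^{c-1}}\le Cp^{\frac{m+1}{m+c}} .
\]

\segment{onedisk}{One residue disk}
It remains to show that a residue disk contains $O(1)$ solutions. Bounds of this kind appear in \cite{BDeff,Betts}; we give a short argument which suffices here.

Since $c\ge1$, some nonzero polynomial $P$ of degree at most a constant $D_0$ vanishes on $W$. Let $z_0\in(X\cap V_i)(\Zp)$, and let $\tau=t_i-t_i(z_0)\in p\Zp$ be the parameter on its disk. Then $\gamma_z=T(\tau)\gamma_{z_0}$, where $T(\tau)$ is parallel transport. Let $P_1(\gamma)$ be a scalar multiple of $P(\gamma\gamma_{z_0})$ which has coefficients in $\Zp$ and is nonzero modulo $p$. It has weight at most $nD_0$. The solutions in the disk are zeros of
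\[
P_1(T(\tau))=\sum_{j\ge0}(\partial_i^jP_1)(z_0,1)\,\frac{\tau^j}{j!},\qquad\partial_i=\frac d{dt_i}+L_{\omega_i/dt_i}.
\]
The numbers $(\partial_i^jP_1)(z_0,1)$ lie in $\Zp$.

Consider the $R$-scheme of finite type of pairs $(x,[P'])$, where $x\in X\cap V_i$ and $P'$ is a nonzero polynomial of weight $\le nD_0$, up to scaling. By (P3), the equations $(\partial_i^jP')(x,1)=0$, $j\ge0$, have no common solution in characteristic zero. By noetherianity the same is true of the equations with $j\le j_0$, for a constant $j_0$, and it remains true in every large characteristic.

So $(\partial_i^jP_1)(z_0,1)$ is a unit for some $j\le j_0$. As a power series in $\tau/p$, our function therefore has a coefficient of valuation at most $j_0$, while its $j$th coefficient has valuation at least $j/2$. By Strassman's theorem it has at most $2j_0$ zeros. This completes the proof of theorem \ref{count}. \qed

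\begin{sthm}[Power saving]\label{saving}
There are constants $C$ and $p_0$, depending only on $(X,b,n)$, with the following property. Let $p\ge p_0$, let $\Pi$, $S$ and $(\xi_\ell)$ be as in segment \ref{selmer}, and suppose that $c(\Pi)\ge c\ge2$. Then
\[
\#X(\Zp)_\Pi\le C\,p^{\frac{m+1}{m+c}} .
\]
\end{sthm}

\begin{proof}
Combine proposition \ref{hilb} with theorem \ref{count}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Selmer codimension and sparsity of the Kim locus}\label{dimsec}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\segment{bk}{}
We now fix $S$, take $\Pi=U^\et$, and let $n$ grow. The estimates follow those of Kim \cite{kimii}; we repeat them to check that they are uniform in $p$. Let $\operatorname{Jac}$ be the Jacobian of $\Xb$. The hypothesis of theorem \ref{main}(3) is the following case of the Bloch--Kato conjectures:
\[
\tag{BK}
\dim H^1_f(\QQ,V_p\operatorname{Jac})=\rk\operatorname{Jac}(\QQ),\qquad H^1_f\big(\QQ,\Pi_k^\vee(1)\big)=0\quad(k\ge2).
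\]
In genus zero (BK) is a theorem. Indeed, the nonzero $\Pi_k^\vee(1)$ are then of the form $A(1-j)$, with $A$ an Artin representation and $j\ge1$. Their Selmer groups vanish by finiteness of class groups if $j=1$, and by Soul\'e's theorem \cite{Soule} if $j\ge2$.

\segment{conj}{Complex conjugation}
Let $\lie_j$ be the $j$th graded piece of the descending central series in the \'etale realization, so that $m=\sum_{j\le n}\dim\lie_j$. Let $\sigma$ be a complex conjugation, and let $m^+$ be the dimension of the fixed space of $\sigma$ on $\Lie U^\et$.

Suppose that $X$ has $r\ge1$ geometric cusps, of which $r_1$ are real. Then $\bigoplus\lie_j$ is free on $\lie_1$, which has dimension $\lambda=2g+r-1\ge2$, and $\tr(\sigma\mid\lie_1)=1-r_1$. Witt's formula gives $\dim\lie_j\sim\lambda^j/j$ and
\[
\tr(\sigma\mid\lie_j)=\frac1j\sum_{e\mid j}\mu(e)\,\tr(\sigma^e\mid\lie_1)^{j/e}.
\]
If $g=0$ and $r_1=r$, then $\sigma$ acts on $\lie_j$ by $(-1)^j$. Otherwise $|1-r_1|<\lambda$, and the trace is $o(\dim\lie_j)$.

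Suppose that $X$ is projective. Then there is one quadratic relation, and Labute's description of the graded Lie algebra \cite{Labute} gives a similar formula. The term $\tr(\sigma^e\mid\lie_1)^{j/e}$ is replaced by the sum of the $(j/e)$th powers of the roots of $x^2-\tr(\sigma^e\mid\lie_1)x+(-1)^e$. These roots are $\pm1$ for odd $e$, and $\lambda^{\pm1}$ for even $e$, where $\lambda=g+\sqrt{g^2-1}$. Again $\dim\lie_j\sim\lambda^j/j$, and the trace is $o(\dim\lie_j)$.

Consequently, as $n\to\infty$ through even values,
\[
\tag{*}
\frac{m^+}m\longrightarrow
\begin{cases}
(r-1)/r&\text{if $g=0$ and all cusps are real,}\\
1/2&\text{otherwise.}
\end{cases}
\]
In every case $\lambda>\max(g,1)$. None of these numbers depends on $p$.

\begin{sprop}\label{codim}
Under (BK) we have $c(U^\et)\ge m^+-o(m)$ as $n\to\infty$, with an error term independent of $p$.
\end{sprop}

\begin{proof}
For a representation $M$ of negative weight which is crystalline at $p$, Poitou--Tate duality gives \cite[II.2.2]{FPR}
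\begin{multline*}
\dim H^1_f(\Qp,M)-\dim H^1_f(\QQ,M)\\
=\dim M^{\sigma=1}+\dim H^0(\QQ,M^\vee(1))-\dim H^1_f(\QQ,M^\vee(1)).
\end{multline*}
So under (BK), the first two terms in the definition of $c(U^\et)$ contribute at least $m^+-g-\rk\operatorname{Jac}(\QQ)$.

For $\ell\in S$, local duality and the Euler characteristic formula give
\[
\dim H^1(\QQ_\ell,\Pi_k)=\dim H^0(\QQ_\ell,\Pi_k)+\dim H^0(\QQ_\ell,\Pi_k^\vee(1)).
\]
Summed over $k$, this is at most the number of eigenvalues of weight $0$ or $-2$ of a Frobenius element at $\ell$ on $\bigoplus_{j\le n}\lie_1^{\otimes j}$. Its eigenvalues on $\lie_1$ have weights $0,-1,-2$, and at most $g$ of them have weight $0$. A product of weight $0$ or $-2$ has at most two factors of nonzero weight. So the number in question is $O(n^3\max(g,1)^n)$, which is $o(m)$.
\end{proof}

\segment{mainproof}{Proof of theorem \ref{main}}
Let $\delta$ be the limit in \ref{conj}(*). By proposition \ref{codim} we can choose an even $n$ and an integer $c\ge2$, both independent of $p$, such that $c(U^\et)\ge c$ whenever (BK) holds, and
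\[
\frac{m+1}{m+c}\le\frac1{1+\delta}+\epsilon .
\]
The number $1/(1+\delta)$ is $r/(2r-1)$ in the first case of \ref{conj}(*), and $2/3$ in the second. Now apply theorem \ref{saving}, recalling that (BK) holds in genus zero. \qed

\segment{example}{Example}
For the thrice punctured line, $\lie_1,\dots,\lie_6$ have dimensions $2,1,2,3,6,9$. In depth $6$ we get $m=23$ and $c=15-2\,\#S$. For $S=\{2,3\}$ this gives $\#X(\Zp)_6=O(p^{12/17})$.

We end with two consequences in positive genus.

\begin{scor}\label{opens}
Suppose that $X$ admits a nonconstant morphism to the complement of $r\ge3$ rational points in $\PP^1$. Then, unconditionally,
\[
\#X(\Zp)_{\rm Kim}=O_\epsilon\big(p^{\frac r{2r-1}+\epsilon}\big).
\]
\end{scor}

\begin{proof}
After enlarging $S$, the morphism sends the Kim locus of $X$ into that of the target. Its fibers have bounded size, so theorem \ref{main}(1) applies.
\end{proof}

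\begin{scor}[Quadratic Chabauty]\label{quad}
Let $X$ be projective, let $\rho$ be the rank of the N\'eron--Severi group of $\operatorname{Jac}$ over $\QQ$, and suppose that
\[
c:=g+\rho-1-\rk\operatorname{Jac}(\QQ)\ge2 .
\]
Then for large $p$ such that the Tate--Shafarevich group of $\operatorname{Jac}$ has finite $p$-part, the quadratic Chabauty set of \cite{BD} has $O(p^{(m+1)/(m+c)})$ points, where $m=2g^2+g-1$.
\end{scor}

\begin{proof}
By \cite{BD}, the depth two group has a quotient $\Pi$ which is an extension of $V_p\operatorname{Jac}$ by $\Qp(1)^{\rho-1}$. For $S=\emptyset$ we have $c(\Pi)=c$. The quadratic Chabauty set lies in the union of the sets $X(\Zp)_\Pi$, taken over all families $(\xi_\ell)$ coming from local points. The number of such families is at most the product of the numbers of irreducible components of the fibers of a regular model \cite{Betts}, which is independent of $p$. Apply theorem \ref{saving} to each.
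\end{proof}

\begin{thebibliography}{99}

\bibitem{nabsd} J.~S. Balakrishnan, I.~Dan-Cohen, M.~Kim, and S.~Wewers. A non-abelian conjecture of Tate--Shafarevich type for hyperbolic curves. \emph{Math. Ann.} 372 (2018).

\bibitem{BD} J.~S. Balakrishnan and N.~Dogra. Quadratic Chabauty and rational points I: $p$-adic heights. \emph{Duke Math. J.} 167 (2018).

\bibitem{BDeff} J.~S. Balakrishnan and N.~Dogra. An effective Chabauty--Kim theorem. \emph{Compos. Math.} 155 (2019).

\bibitem{Besser} A.~Besser. Coleman integration using the Tannakian formalism. \emph{Math. Ann.} 322 (2002).

\bibitem{BesserFin} A.~Besser. Finite and $p$-adic polylogarithms. \emph{Compos. Math.} 130 (2002).

\bibitem{Betts} L.~A. Betts. Weight filtrations on Selmer schemes and the effective Chabauty--Kim method. \emph{Compos. Math.} 159 (2023).

\bibitem{BCL} L.~A. Betts, D.~Corwin, and M.~Leonhardt. Bounds on the Chabauty--Kim locus of hyperbolic curves. \emph{Int. Math. Res. Not.} (2024).

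\bibitem{BKL} L.~A. Betts, T.~Kumpitsch, and M.~L\"udtke. Chabauty--Kim and the section conjecture for locally geometric sections. Preprint, 2023.

\bibitem{Bombieri} E.~Bombieri. Counting points on curves over finite fields (d'apr\`es S.~A. Stepanov). \emph{S\'eminaire Bourbaki}, exp.~430 (1973).

\bibitem{Chardin} M.~Chardin. Une majoration de la fonction de Hilbert et ses cons\'equences pour l'interpolation alg\'ebrique. \emph{Bull. Soc. Math. France} 117 (1989).

\bibitem{CLS} B.~Chiarellotto and B.~Le~Stum. $F$-isocristaux unipotents. \emph{Compos. Math.} 116 (1999).

\bibitem{Coleman} R.~F. Coleman. Effective Chabauty. \emph{Duke Math. J.} 52 (1985).

\bibitem{CDCL} D.~Corwin, I.~Dan-Cohen, and M.~L\"udtke. Mixed Tate Chabauty--Kim beyond the polylog quotient. arXiv:2610.25365.

\bibitem{DCS} I.~Dan-Cohen and T.~Schlank. Rational motivic path spaces and Kim's relative unipotent section conjecture. arXiv preprint, 2017.

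\bibitem{Deligne89} P.~Deligne. Le groupe fondamental de la droite projective moins trois points. In \emph{Galois groups over $\QQ$}, Springer, 1989.

\bibitem{DI} P.~Deligne and L.~Illusie. Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham. \emph{Invent. Math.} 89 (1987).

\bibitem{Faltings} G.~Faltings. Crystalline cohomology and $p$-adic Galois-representations. In \emph{Algebraic analysis, geometry, and number theory}, Johns Hopkins Univ. Press, 1989.

\bibitem{FPR} J.-M. Fontaine and B.~Perrin-Riou. Autour des conjectures de Bloch et Kato. In \emph{Motives}, Proc. Sympos. Pure Math. 55, part 1, 1994.

\bibitem{Fulton} W.~Fulton. \emph{Intersection theory}. Second edition, Springer, 1998.

\bibitem{GW} A.~Ghosh and K.~Ward. The number of roots of polynomials of large degree in a prime field. \emph{Int. Math. Res. Not.} (2015).

\bibitem{Hadian} M.~Hadian. Motivic fundamental groups and integral points. \emph{Duke Math. J.} 160 (2011).

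\bibitem{HB} D.~R. Heath-Brown. An estimate for Heilbronn's exponential sum. In \emph{Analytic number theory}, vol.~2, Birkh\"auser, 1996.

\bibitem{kimi} M.~Kim. The motivic fundamental group of $\PP^1\setminus\{0,1,\infty\}$ and the theorem of Siegel. \emph{Invent. Math.} 161 (2005).

\bibitem{kimii} M.~Kim. The unipotent Albanese map and Selmer varieties for curves. \emph{Publ. Res. Inst. Math. Sci.} 45 (2009).

\bibitem{Labute} J.~P. Labute. On the descending central series of groups with a single defining relation. \emph{J. Algebra} 14 (1970).

\bibitem{Mitkin} D.~A. Mit'kin. Stepanov method of the estimation of the number of roots of some equations. \emph{Math. Notes} 51 (1992).

\bibitem{Nesterenko} Yu.~V. Nesterenko. Modular functions and transcendence questions. \emph{Sb. Math.} 187 (1996).

\bibitem{Olsson} M.~C. Olsson. Towards non-abelian $p$-adic Hodge theory in the good reduction case. \emph{Mem. Amer. Math. Soc.} 210 (2011).

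\bibitem{Philippon} P.~Philippon. Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs. \emph{Bull. Soc. Math. France} 114 (1986).

\bibitem{Soule} C.~Soul\'e. $K$-th\'eorie des anneaux d'entiers de corps de nombres et cohomologie \'etale. \emph{Invent. Math.} 55 (1979).

\bibitem{Stepanov} S.~A. Stepanov. The number of points of a hyperelliptic curve over a finite prime field. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 33 (1969).

\bibitem{Strichartz} R.~S. Strichartz. The Campbell--Baker--Hausdorff--Dynkin formula and solutions of differential equations. \emph{J. Funct. Anal.} 72 (1987).

\bibitem{Zehavi} S.~Zehavi. The Chabauty--Kim dimension inequality via noncommutative Iwasawa theory. arXiv:2611.18218.

\end{thebibliography}

\end{document}
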